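# The Zone of a Convex Curve in an Arrangement of Lines Has Linear Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** The zone of a curve in an arrangement of $n$ lines is the set of cells that the curve meets, and its size is the total number of edges of these cells. We prove that the zone of any convex curve has size $O(n)$, with a constant that does not depend on the curve. The best previous bound, even for a circle, was $O(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function. Our bound is optimal, and it does not hold for pseudolines. It extends to algebraic curves of bounded degree and to lower envelopes of chords of a convex curve.

## 1. Introduction

The zone of a line in an arrangement of $n$ lines has size $O(n)$ [5, 8]. This theorem underlies the incremental construction of arrangements, and it is natural to ask whether it holds for other curves. Bern, Eppstein, Plassmann and Yao [3] gave linear bounds for convex polygons with a bounded number of sides. For an arbitrary convex curve, the work of Edelsbrunner, Guibas, Pach, Pollack, Seidel and Sharir [7] gives $O(n\alpha(n))$, by reading the edges of the zone as a Davenport–Schinzel sequence of order 3.

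Whether the factor $\alpha(n)$ is needed is a long-standing question, already for a circle (see [10]). Such sequences can have length $\Theta(n\alpha(n))$ [9], this length is attained by lower envelopes of line segments [11], and the zone bound is tight for pseudolines. A proof of a linear bound must therefore use both straightness and convexity. The closest earlier work is that of Nivasch [10]. He showed that, for a circle, a certain Hart–Sharir sequence cannot occur, which rules out the standard superlinear construction. To our knowledge, the upper bound itself has never been improved.

This paper proves that the zone of every convex curve has size $O(n)$ (Theorem 4.10).

One step of our proof resembles an idea that Boissonnat, Devillers and Lazard [4] used to find the part of a circle that bounds the free space of a legged robot. The regions they have to unite are not bounded by a single pair of envelopes. They sort pieces of these regions into two classes, each crossed by a common line, and each class then reduces to envelopes of curves that meet at most once.

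Likewise, we sort the chords of the convex curve into classes, each crossed by a common vertical line. The interactions inside a class have linear cost. Here the number of classes is unbounded, and the difficulty lies in the envelopes that take one chord from each of many classes. Convexity forces the endpoints of such chords to be spaced roughly like geometric progressions. We then cut the curve between these endpoints, so that the envelope is paid for by the cuts it creates.

The distinction between chords that stay in an interval and chords that leave it comes from Hart and Sharir [9]. Inequalities between the gaps of consecutive endpoints were used for the parabola by Nivasch [10].

Section 2 fixes the notations, and Section 3 reduces the problem to counting objects that we call jumps. We count them in Section 4. Section 5 gives some extensions.

## 2. Notations and previous results

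Let $L$ be a set of $n\ge 1$ lines. A *cell* is a connected component of the complement of their union. A *convex curve* is a subset of the boundary of a planar convex set. The *zone* of a curve $\Gamma$ is the set of cells that meet $\Gamma$, and its *size* is the sum of their numbers of edges. Unless stated otherwise, the constants in $O(\cdot)$ are absolute.

The main proof uses one earlier theorem, due to Alevizos, Boissonnat and Preparata.

**Theorem 2.1** ([1]). *A single face of an arrangement of $m$ half-lines in the plane has $O(m)$ edges.*

### General position assumption

We assume that $\Gamma$ is the boundary of a compact, strictly convex body $K$ and has a unique tangent at every point. We also assume that no two lines are parallel, no three are concurrent, no line is tangent to $\Gamma$, and no two lines meet on $\Gamma$.

This loses no generality. Choose a point of $\Gamma$ in each cell of the zone. These points lie on the boundary of their convex hull. If a smooth, strictly convex body approximates that hull closely enough, its boundary meets all these cells, because cells are open. After a sufficiently small perturbation of the lines, each of these cells still meets that boundary and keeps all its edges.

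## 3. From cells to jumps

In each cell of the zone we choose one point of $\Gamma$, called a *foothold*. The lines cut $\Gamma$ in at most $2n$ points, so there are at most $2n$ footholds.

A line that meets $K$ splits $\Gamma$ into two open arcs, called its *caps*. A foothold $p$ *sees* a cap $A$ if $p\in A$ and the line of $A$ supports an edge of the cell of $p$ that meets the interior of $K$. The next lemma is a form of the usual ordering property behind the bound of [7].

**Lemma 3.1.** *Orient $\Gamma$ in either way. Let $p\ne p'$ be footholds that see distinct caps $A$ and $A'$, respectively. Suppose that the arc from $p$ to $p'$ lies in $A\cap A'$. Then, moving forward from $p'$, we leave $A'$ before we leave $A$.*

*Proof.* Let $Q$ be the intersection of $K$ with the two closed half-planes that are bounded by the lines of $A$ and $A'$ and contain these caps. The cells of $p$ and $p'$ lie in both half-planes.

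Choose a point $e$, interior to $K$, in the relative interior of the edge that the line of $A$ contributes to the cell of $p$. Choose $e'$ similarly for $A'$ and $p'$. Then $p,p',e,e'$ are distinct points on the boundary of the convex set $Q$. The segments $pe$ and $p'e'$ run through different cells, so they are disjoint. Hence the cyclic order on $\partial Q$ is $p,p',e',e$.

If we left $A$ first, $\partial Q$ would next follow its side on the line of $A$, and would reach $e$ before $e'$. This is a contradiction. ∎

Choose a point $O\in\Gamma$ that is not a foothold and lies on no line of $L$. Apply a projective map that sends the tangent at $O$ to infinity and the other lines through $O$ to vertical lines. We may then view $\Gamma\setminus\{O\}$ as the graph of a strictly convex differentiable function $f:\mathbb R\to\mathbb R$. We identify the points of this graph with their abscissae.

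A *jump* of a cap $A$ is a triple $(A,p,p')$, where $p<p'$ are consecutive among the footholds that see $A$.

**Lemma 3.2.** *Let $J_1<\dots<J_r$ be disjoint intervals. There are at most $2(r-1)$ jumps $(A,p,p')$ such that, for some $u<v$, we have $p\in J_u$ and $p'\in J_v$, and $A$ contains the smallest interval that contains $J_u\cup\dots\cup J_r$. The same holds with left and right exchanged.*

*Proof.* Let $(A,p,p')$ and $(B,q,q')$ be two such jumps, with index pairs $(u,v)$ and $(u',v')$. Jumps of the same cap do not overlap, so $A\neq B$ in both cases below.

If $(u,v)=(u',v')$, Lemma 3.1 applied to $p,q'$ and to $q,p'$ gives opposite conclusions. If $u<u'<v<v'$, the same happens with $q,p'$ and $p',q'$.

The index pairs thus form a simple outerplanar graph on $r$ vertices, which has at most $2(r-1)$ edges. ∎

A line that meets $K$ does so in a *chord*, with endpoints $a<b$. The chord *spans* the points of the interval $(a,b)$, which is its cap not containing $O$. When we say that a foothold sees a chord, or speak of the jumps of a chord, we refer to this cap.

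**Proposition 3.3.** *The size of the zone is at most $O(n)$ plus the total number of jumps of the chords.*

*Proof.* Consider first the edges that miss $K$. Remove the interior of $K$ from every line, and shorten each line that misses $K$ to a half-line that has all the vertices of that line in its interior. This gives at most $2n$ half-lines. Every cell of the zone lies in the face of their arrangement that contains the interior of $K$. Each edge under consideration contains an edge of that face and bounds at most two cells. By Theorem 2.1, these edges contribute $O(n)$.

The other edges correspond to the pairs formed by a foothold and a cap that it sees. Their number exceeds the number of jumps of all caps by at most $2n$.

A cap that contains $O$ consists of $O$ and two intervals $(-\infty,a)$ and $(b,+\infty)$. At most one of its jumps goes from the first interval to the second. Lemma 3.2, with one interval $J_u$ reduced to each foothold, bounds all the remaining jumps of such caps by $8n$. ∎

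For chords, Lemma 3.1 reads as follows, where $b(c)$ denotes the right endpoint of $c$.

> $(*)$ If distinct chords $c$ and $d$ both span the footholds $p<p'$, and if $p$ sees $c$ and $p'$ sees $d$, then $b(d)<b(c)$.

## 4. Counting the jumps

The footholds and the jumps are now fixed. In particular, they are not recomputed when we pass to a subfamily of chords.

We count the jumps that pass over a given finite set of points. Section 4.2 reduces this problem to the same problem for certain subsets, and Section 4.3 shows that these subsets have additional geometric structure. A bounded number of such reductions leads to sets of constant size (Sections 4.4 and 4.5).

### 4.1. Sparse sets

A *cut* is a real number that is neither a foothold nor an endpoint of a chord. A set of cuts *stabs* a jump $(c,p,p')$ if it meets the interval $(p,p')$.

**Definition 4.1.** A finite set $T$ of cuts is *$\kappa$-sparse* if, for every family $\mathcal C$ of chords, $T$ stabs at most $\kappa(|\mathcal C|+|T|)$ jumps of the chords of $\mathcal C$.

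**Lemma 4.2.**

1. *A set of at most $h$ cuts is $h$-sparse.*
2. *The union of a $\kappa$-sparse set and a $\kappa'$-sparse set is $(\kappa+\kappa')$-sparse.*
3. *Let $T_0$ be $\kappa$-sparse, and let a $\kappa$-sparse set $T_H$ be given in each component $H$ of $\mathbb R\setminus T_0$. Then the union $T$ of all these sets is $(\kappa^2+2\kappa)$-sparse.*

*Proof.* One cut stabs at most one jump of each chord, which gives (1). Statement (2) is immediate.

For (3), the set $T_0$ stabs $N\le\kappa(|\mathcal C|+|T_0|)$ jumps. Let $n_H$ be the number of chords of $\mathcal C$ seen from footholds in $H$. Then $\sum_H n_H\le|\mathcal C|+N$. Every other jump stabbed by $T$ lies in some $H$ and is stabbed by $T_H$. The total is at most
$$N+\kappa\sum_H(n_H+|T_H|)\le(\kappa^2+2\kappa)(|\mathcal C|+|T|).\qquad ∎$$

### 4.2. Reduction to fans

A *fan* is a set of chords, each of which has a relative interior point strictly below the lines of all the others. Thus every chord of a fan appears on the lower envelope of these lines, at a point above the curve.

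We number the chords $c_1,\dots,c_m$ of a fan by increasing slopes $s_1<\dots<s_m$. We write $a_t<b_t$ for the endpoints of $c_t$, and $c_t(x)$ for the ordinate of its line at $x$. Let $z_t\in(a_t,b_t)$ be an abscissa where $c_t$ is strictly lowest. Then
$$a_1<\dots<a_m<z_m<\dots<z_1<b_1<\dots<b_m. \tag{4.1}$$

Indeed, let $t<u$. Since $c_u-c_t$ is increasing, we have $z_u<z_t$. Since $a_u<z_u$, we have $c_t(a_u)>c_u(a_u)=f(a_u)$, so $c_t$ spans $a_u$. Symmetrically, $c_u$ spans $b_t$.

**Definition 4.3.** Let $T$ be a nonempty finite set of cuts.

- A chord is *inner* if both its endpoints lie between $\min T$ and $\max T$.
- A *grouping* is a partition of the inner chords into classes such that the chords of each class span a common point.
- Given some groupings, a fan of inner chords is *reduced* if no two of its chords share a class, and if each of the intervals $(a_t,a_{t+1})$ and $(b_t,b_{t+1})$ contains at least two cuts of $T$.
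- A *left separator* of a reduced fan consists of $m-1$ cuts of $T$, one in each interval $(a_t,a_{t+1})$. A *right separator* is defined likewise with the $b_t$.

The next proposition is the combinatorial core of the proof.

**Proposition 4.4.** *Let $T$ and at most two groupings be given, and let $\kappa\ge1$. If all left and right separators of all reduced fans are $\kappa$-sparse, then $T$ is $(2\kappa+24)$-sparse.*

*Proof.* Fix a family $\mathcal C$. We may assume that each of its chords spans a cut of $T$. Besides the given groupings, we classify the chords by the first cut that they span, and also by the last one. Every chord now lies in at most four classes, and the chords of each class span a common point.

We build a tree of open intervals from the top down, with root $\mathbb R$. A node $I$ that contains no cut of $T$ is a leaf, and we put $T_I=\emptyset$. Otherwise we choose a nonempty set $T_I\subseteq T\cap I$, and the children of $I$ are the components of $I\setminus T_I$. At the root, $T_I$ is any single cut.

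Let $J$ be a child of $I$. To choose $T_J$, define $F(J)$ as the set of chords of $\mathcal C$ that

- have their left endpoint in $J$,
- have their right endpoint to the right of $I$, and
- are seen from a foothold of $I$ lying to the right of $J$.

For each $c\in F(J)$, fix one such foothold $p(c,J)$. Every chord of $F(J)$ spans $p(c,J)$, so the part in $K$ of the cell of that foothold lies below all their lines. As $c$ contributes an edge to this part, $F(J)$ is a fan.

Let $R(J)$ be a maximal subset of $F(J)$ in which no two chords share a class. At most one of its chords spans $\min T$, and at most one spans $\max T$. Remove these and keep every second remaining chord, starting with the first. The result is a reduced fan with at least $(|R(J)|-2)/2$ chords. Choose a left separator of it, which is empty if the fan has at most one chord. This separator lies in $J$.

Exchanging left and right, we define $F'(J)$ and $R'(J)$ and obtain a right separator in $J$. We let $T_J$ be the union of the two separators. If this union is empty and $J$ is not a leaf, we take any single cut of $T\cap J$ instead.

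Every $T_J$ is then $2\kappa$-sparse, and
$$|R(J)|,\ |R'(J)|\le 2|T_J|+4. \tag{4.2}$$
The sets $T_I$ partition $T$, and the tree has at most $2|T|$ nodes other than the root.

**Fact 1.** *The number of jumps of $\mathcal C$ stabbed by $T$ is at most*
$$2\kappa(|\mathcal C|+|T|)+4|T|+\sum_J\bigl(|F(J)|+|F'(J)|\bigr).$$

Assign a stabbed jump $(c,p,p')$ to the deepest node $I$ that contains $p$ and $p'$. The jump is stabbed by $T_I$.

If both endpoints of $c$ lie in $I$, then $I$ is the deepest node that contains them. Each chord has only one such node. Since each $T_I$ is $2\kappa$-sparse, there are at most $2\kappa(|\mathcal C|+|T|)$ jumps of this kind in total.

Suppose that the right endpoint of $c$ lies to the right of $I$, and let $J$ be the child that contains $p$. If the left endpoint of $c$ lies in $J$, then $c\in F(J)$, and our jump is the only jump of $c$ that leaves $J$. Otherwise Lemma 3.2 applies to the children of $I$, and there are at most $2|T_I|$ such jumps at $I$. The case where the left endpoint of $c$ lies to the left of $I$ is symmetric. This proves Fact 1.

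**Fact 2.** *For each class $G$, we have $\sum_J\max(0,|F(J)\cap G|-1)\le2|G|$. The same holds for $F'$.*

Let $g$ be a point spanned by all the chords of $G$. The sum counts the pairs $c,d$ that are consecutive in a fan $F(J)\cap G$, with $b(c)<b(d)$. By $(*)$, we have $p(d,J)\le p(c,J)$. If $p(c,J)\le g$, we give an *early* charge to $d$. Otherwise we give a *late* charge to $c$.

Suppose that a chord belongs to $F(J)$ and to $F(\tilde J)$, with $J\ne\tilde J$. Both nodes contain its left endpoint, so they are nested, say $J\subset\tilde J$. Then the parent of $J$ is contained in $\tilde J$. Hence all the footholds fixed for $J$ precede those fixed for $\tilde J$.

If $d$ gets early charges from a pair $c,d$ at $J$ and a pair $\tilde c,d$ at $\tilde J$, then
$$p(c,J)<p(d,\tilde J)\le p(\tilde c,\tilde J)\le g.$$
Both $c$ and $d$ span $p(c,J)$ and $g$, so they span $p(d,\tilde J)$. Now $(*)$ gives $b(d)<b(c)$, a contradiction.

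If $c$ gets late charges from a pair $c,d$ at $J$ and a pair $c,\tilde d$ at $\tilde J$, then
$$g<p(c,J)<p(\tilde d,\tilde J).$$
Both $c$ and $\tilde d$ span $g$ and $p(\tilde d,\tilde J)$, so they span $p(c,J)$. Now $(*)$ gives $b(\tilde d)<b(c)$, again a contradiction.

Each chord is thus charged at most twice, which proves Fact 2.

By maximality, every chord of $F(J)\setminus R(J)$ shares a class with a chord of $R(J)$. Fact 2 and (4.2) therefore give
$$\sum_J|F(J)|\le\sum_J|R(J)|+8|\mathcal C|\le10|T|+8|\mathcal C|,$$
and likewise for $F'$. Substituting in Fact 1 completes the proof. ∎

### 4.3. Properties of the fans

We need several systems of coordinates. A *chart* for $T$ is a system of projective coordinates $(x,y)$, finite on the convex hull of the arc from $\min T$ to $\max T$, in which this arc is the graph of a strictly convex differentiable function. In any chart, we call this function $f$ and write $\sigma=f'$.

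Sparseness does not depend on the chart. Neither does the notion of a fan of inner chords, since "below a chord" means "on the side of its cap". A change of chart may exchange left and right, and Proposition 4.4 is symmetric in this respect. A chart for $T$ is also a chart for its subsets.

We use the following changes of chart, where $x_0$ and $w$ are constants. In each row, the new slope increases strictly with the new abscissa, as required.

| New coordinates | Condition on the arc | New slope | Left and right |
|---|---|---|---|
| $(x+x_0,\ y)$ | none | $\sigma$ | kept |
| $(x_0-x,\ y-wx)$ | none | $w-\sigma$ | exchanged |
| $(-y,\ -x)$ | $\sigma>0$ | $1/\sigma$ | exchanged |
| $(y,\ x_0-x)$ | $\sigma>0$ | $-1/\sigma$ | kept |
| $(y-wx,\ x)$ | $\sigma<w$ | $-1/(w-\sigma)$ | exchanged |
| $(1/x,\ y/x)$ | $x>0$ | $f-x\sigma$ | exchanged |

A function is *lacunary* on a finite set of points if it is positive and strictly monotone on the smallest arc that contains them, and if its values at any two of them differ by a factor of at least 2. A function that is lacunary on $T$ is lacunary on the left endpoints of a reduced fan, because two cuts lie between any two of them. The same holds for the right endpoints.

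A sequence of positive numbers is *$h$-thin* if every interval $[\rho,2\rho]$ contains at most $h$ of its terms.

**Lemma 4.5.** *Consider a reduced fan and a function $\varphi$ that is positive and strictly monotone on $[a_1,a_m]$. If the sequence $\varphi(a_t)$ is $h$-thin, then every left separator is a union of $h+1$ sets on each of which $\varphi$ is lacunary.*

*Proof.* An endpoint lies between any two cuts of the separator, so the values of $\varphi$ at these cuts are $(h+1)$-thin. Number the cuts from left to right, and split them by their index modulo $h+1$. ∎

Our groupings come from a standard dyadic rounding. The *key* of an interval $(u,v)$ is the pair of integers $(k,j)$ given by
$$2^{k+1}\le v-u<2^{k+2},\qquad j=\lfloor u/2^k\rfloor+1.$$
The interval contains the point $j2^k$.

For a chord with endpoints $a<b$ and slope $s$, the *abscissa key* is the key of $(a,b)$, and the *slope key* is the key of $(\sigma(a),s)$. Chords with the same abscissa key span the point $x=j2^k$. Chords with the same slope key span the point where $\sigma=j2^k$, since $\sigma(a)<s<\sigma(b)$. In every chart, each kind of key thus defines a grouping.

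**Lemma 4.6.** *Let $(u_t,v_t)$ be intervals with distinct keys. Suppose that, for some $w$ and all $t$,*
$$\tfrac12(w-u_t)\le v_t-u_t\le2(w-u_t).$$
*Then the sequence $w-u_t$ is 36-thin.*

*Proof.* If $w-u_t\in[\rho,2\rho]$, then $\rho/8<2^k\le2\rho$, which leaves four values for $k$. Moreover, $u_t$ lies in a fixed interval of length $\rho<8\cdot2^k$, which leaves at most nine values for $j$. ∎

The next two lemmas contain the geometry of the proof. They hold in any chart.

**Lemma 4.7.** *Consider a fan with distinct slope keys, and put $z=z_m$.*

1. *If $i\le j$ and $z-a_i\le2(z-a_j)$, then the sequence $s_j-\sigma(a_t)$, $i\le t\le j$, is 36-thin.*
2. *If $\sigma$ is lacunary on the left endpoints, then the sequence $z-a_t$, $1\le t\le m$, is 37-thin.*

*Proof.* (1) Let $i\le t\le j$, and let $\tau$ be the tangent line at $a_t$. By convexity, $c_j(a_j)=f(a_j)\ge\tau(a_j)$. Since $z\le z_j$ and $s_j\ge s_t$, we also have $c_j(z)\le c_t(z)$. Hence
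$$(s_j-\sigma(a_t))(z-a_j)\le c_j(z)-\tau(z)\le c_t(z)-\tau(z)=(s_t-\sigma(a_t))(z-a_t).$$
As $z-a_t\le2(z-a_j)$, this gives
$$0<s_t-\sigma(a_t)\le s_j-\sigma(a_t)\le2(s_t-\sigma(a_t)).$$
Apply Lemma 4.6 with $w=s_j$.

(2) The indices $t$ with $z-a_t\in[\rho,2\rho]$ form a range $i,\dots,j$, to which (1) applies. For $i\le t<j$ we have $0<\sigma(a_t)\le\sigma(a_j)/2<s_j/2$, so $s_j-\sigma(a_t)\in[s_j/2,s_j]$. Hence $j-i\le36$. ∎

**Lemma 4.8.** *Suppose that $f$ is positive and decreasing, and is lacunary on the left endpoints of a fan. Then $(a_t+b_t)/2<b_1$ for all $t<m$. If the abscissa keys are distinct, the sequence $b_1-a_t$, $1\le t\le m$, is 37-thin.*

*Proof.* All the chords have negative slopes. For $t<m$, (4.1) gives $z_t>a_{t+1}$, so
$$c_t(z_t)<c_{t+1}(z_t)<f(a_{t+1})\le\frac{f(a_t)}2<c_t\Bigl(\frac{a_t+b_t}2\Bigr).$$
Therefore $(a_t+b_t)/2<z_t<b_1$. It follows that $b_1-a_t\le b_t-a_t\le2(b_1-a_t)$. Apply Lemma 4.6 to the indices $t<m$, with $w=b_1$. ∎

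### 4.4. Lacunary sets of cuts

**Proposition 4.9.** *A finite set $T$ of cuts is $O(1)$-sparse if it has a chart in which one of the following holds:*

1. *$x$ and $\sigma$ are lacunary on $T$;*
2. *$x$ and $f$ are lacunary on $T$, and $f$ is decreasing;*
3. *$f$ and $-\sigma$ are lacunary on $T$;*
4. *$\sigma$ is lacunary on $T$;*
5. *$x$ is lacunary on $T$.*

*Proof.* We treat the cases in order, and each uses only earlier ones. By Proposition 4.4 and Lemma 4.2, it suffices to choose at most two groupings and to split every separator of a reduced fan into $O(1)$ sets that are $O(1)$-sparse. These sets are subsets of $T$, so they inherit the hypothesis on $T$. Fans with $m\le1$ have empty separators and can be ignored.

**Case 1.** Group by slope keys, and put $z=z_m$. For $t<m$ we have $0<a_t\le a_m/2<z/2$, so $z-a_t\in[z/2,z]$. By Lemma 4.7(2), $m-1\le37$. Every separator thus has at most 37 cuts.

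**Case 2.** No grouping is needed. If $m\ge3$, Lemma 4.8 with $t=2$ gives $b_2<2b_1$, because $a_2>0$. This is impossible, since $x$ is lacunary on the right endpoints. Every separator thus has at most one cut.

**Case 3.** Group by the abscissa keys of the given chart and by the slope keys of the chart $(-x,y)$.

By Lemmas 4.8 and 4.5, a left separator is a union of 38 sets on which $b_1-x$ is lacunary. In the chart $(b_1-x,y)$ the slope is $-\sigma$, so each of these sets falls under Case 1.

In the chart $(-x,y)$, the slope is lacunary and the right endpoints become left endpoints. Lemmas 4.7(2) and 4.5 give a constant $z$ such that a right separator is a union of 38 sets on which $x+z$ is lacunary. In the chart $(x+z,y)$, each of these sets falls under Case 2.

**Case 4.** The chart $(-y,-x)$ satisfies the same hypothesis and exchanges left and right. We group by the slope keys of both charts, so it suffices to treat left separators.

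By Lemmas 4.7(2) and 4.5, a left separator is a union of 38 sets on which $z_m-x$ is lacunary. In the chart $(y,z_m-x)$, the ordinate is $z_m-x$ and the slope is $-1/\sigma$. Each of these sets therefore falls under Case 3.

**Case 5.** The chart $(1/x,y/x)$ satisfies the same hypothesis and exchanges left and right. Again we group by the slope keys of both charts and treat only left separators.

Put $z=z_m$ and $w=s_{m-1}$. Since $0<a_1\le a_{m-1}<z/2$, we have $z-a_1\le2(z-a_{m-1})$. By Lemma 4.7(1), the sequence $w-\sigma(a_t)$, $t\le m-1$, is 36-thin. Lemma 4.5, applied to $c_1,\dots,c_{m-1}$, shows that a left separator consists of its last cut and 37 sets on which $w-\sigma$ is lacunary.

For each of these sets, use the chart $(y-wx,x)$. The ordinate is $x$ and the slope is $-1/(w-\sigma)$, so the set falls under Case 3. ∎

### 4.5. Size of the zone

**Theorem 4.10.** *The zone of a convex curve in an arrangement of $n$ lines has size $O(n)$.*

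*Proof.* We first show that every finite set $T$ of cuts is $O(1)$-sparse. Use the chart of Section 3 and its mirror image $(-x,y)$, and group by the slope keys of both. By Proposition 4.4 and symmetry, it suffices to show that a left separator $S$ of a reduced fan is $O(1)$-sparse.

Put $z=z_m$, and divide the fan into *runs* of consecutive chords according to the value of $\lfloor\log_2(z-a_t)\rfloor$. Let $S_0$ consist of the cuts of $S$ that lie between the left endpoints of two different runs.

The left endpoints of a whole run lie between any two cuts of $S_0$, and an interval $[\rho,2\rho]$ meets only two intervals of the form $[2^k,2^{k+1})$. So the values of $z-x$ on $S_0$ are 3-thin, and $S_0$ is a union of three sets on which $z-x$ is lacunary. By Proposition 4.9(5), in the chart $(z-x,y)$, the set $S_0$ is $O(1)$-sparse.

Now consider a run $c_i,\dots,c_j$. By Lemmas 4.7(1) and 4.5, the set $S\cap(a_i,a_j)$ is a union of 37 sets on which $s_j-\sigma$ is lacunary. By Proposition 4.9(4), in the chart $(-x,y-s_jx)$, it is $O(1)$-sparse.

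The sets coming from different runs lie in different components of $\mathbb R\setminus S_0$. Lemma 4.2(3) now shows that $S$ is $O(1)$-sparse, and hence so is $T$.

Finally, let $T$ contain one cut between each two consecutive footholds. Then $|T|<2n$ and $T$ stabs every jump. The chords therefore have $O(n)$ jumps, and Proposition 3.3 gives the theorem. ∎

The bound is optimal, since every line that crosses the curve contributes an edge to the zone.

## 5. Generalization to other curves and to envelopes

The constant in Theorem 4.10 does not depend on the curve, so the theorem can be applied piece by piece.

**Corollary 5.1.** *The zone of a union of $k$ convex curves has size $O(kn)$. In particular, the zone of a real algebraic curve of degree $d$ has size $O(n)$, with a constant that depends only on $d$.*

*Proof.* The first statement follows by summation. Cutting an algebraic curve at its singular points, and at its isolated inflection points and points of vertical tangency, splits it into points and convex arcs. Their number is bounded in terms of $d$. ∎

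The lower envelope of $n$ arbitrary segments can have $\Omega(n\alpha(n))$ breakpoints [11]. This cannot happen for chords.

**Corollary 5.2.** *The lower envelope of $n$ segments whose endpoints lie on the graph of a strictly convex function has $O(n)$ breakpoints.*

*Proof.* At most $2n$ breakpoints have the abscissa of an endpoint. From any other breakpoint, the vertical segment down to the graph meets none of the supporting lines, except at the breakpoint itself. The breakpoint is therefore a vertex of a cell of the zone of the graph. ∎

Taking the function $x^2$ and subtracting it from the segments, we get the same bound for $n$ translates of the parabola $y=-x^2$, each clipped to the half-plane $y\ge0$.

The sampling method of Clarkson and Shor [6] gives a bound for the vertices close to the zone.

**Corollary 5.3.** *Let $\Gamma$ be a convex curve and let $L$ be a set of $n$ lines in general position. At most $O((k+1)n)$ vertices can be joined to a point of $\Gamma$, lying on no line of $L$, by a segment whose interior meets at most $k$ lines.*

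*Proof.* Keep each line independently with probability $r=1/(k+2)$. Each such vertex is a vertex of the zone in the sample with probability at least $r^2(1-r)^k\ge r^2/e$. The expected size of that zone is $O(rn)$. ∎

## 6. Conclusion

The zone of a convex curve in an arrangement of $n$ lines has size $\Theta(n)$ in the worst case (Theorem 4.10), and the upper bound extends to algebraic curves of bounded degree. Proposition 4.4 depends only on the order in which chords are seen. The inequalities that distinguish lines from pseudolines are those of Lemmas 4.7 and 4.8.

Our constant is very large, because the reductions are nested, and we have not tried to optimize it. Finding the best constant remains open, even for a circle.

We have not treated arrangements of congruent circles, which are the arrangements that arise in [4]. Nor have we treated higher dimensions. There, Aronov, Pellegrini and Sharir [2] bound the zone of a convex surface among $n$ hyperplanes of $\mathbb R^d$ by $O(n^{d-1}\log n)$, and it is natural to ask for $O(n^{d-1})$.

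## References

[1] P. Alevizos, J.-D. Boissonnat and F. P. Preparata, An optimal algorithm for the boundary of a cell in a union of rays, *Algorithmica* 5 (1990), 573–590.

[2] B. Aronov, M. Pellegrini and M. Sharir, On the zone of a surface in a hyperplane arrangement, *Discrete Comput. Geom.* 9 (1993), 177–186.

[3] M. Bern, D. Eppstein, P. Plassmann and F. Yao, Horizon theorems for lines and polygons, in *Discrete and Computational Geometry: Papers from the DIMACS Special Year*, AMS, 1991, 45–66.

[4] J.-D. Boissonnat, O. Devillers and S. Lazard, Motion planning of legged robots, *SIAM J. Comput.* 30 (2000), 218–246.

[5] B. Chazelle, L. J. Guibas and D. T. Lee, The power of geometric duality, *BIT* 25 (1985), 76–90.

[6] K. L. Clarkson and P. W. Shor, Applications of random sampling in computational geometry, II, *Discrete Comput. Geom.* 4 (1989), 387–421.

[7] H. Edelsbrunner, L. Guibas, J. Pach, R. Pollack, R. Seidel and M. Sharir, Arrangements of curves in the plane: topology, combinatorics, and algorithms, *Theoret. Comput. Sci.* 92 (1992), 319–336.

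[8] H. Edelsbrunner, J. O'Rourke and R. Seidel, Constructing arrangements of lines and hyperplanes with applications, *SIAM J. Comput.* 15 (1986), 341–363.

[9] S. Hart and M. Sharir, Nonlinearity of Davenport–Schinzel sequences and of generalized path compression schemes, *Combinatorica* 6 (1986), 151–177.

[10] G. Nivasch, On the zone of a circle in an arrangement of lines, *Discrete Math.* 340 (2017), 1535–1552.

[11] A. Wiernik and M. Sharir, Planar realizations of nonlinear Davenport–Schinzel sequences by segments, *Discrete Comput. Geom.* 3 (1988), 15–47.
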